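# Algebraic linearization of holomorphic families of plane actions, and a non-linearizable action of $S_3$ on $\mathbb C^3$

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $G$ be a complex reductive group and $X$ a connected complex manifold. A *family* is a holomorphic $G$-action
$$(\gamma,s,z)\mapsto (s,\nu(\gamma,s)(z))$$
on $X\times\mathbb C^2$ in which every $\nu(\gamma,s)$ is a polynomial automorphism. It is *linearizable* if there are automorphisms $\psi(s)$ of $\mathbb C^2$, jointly holomorphic in $(s,z)$, such that $\psi(s)\nu(\gamma,s)\psi(s)^{-1}$ is linear and independent of $s$. It is *algebraically linearizable* if the $\psi(s)$ can be taken polynomial.

### Known results

Kraft and Russell [KR] linearized algebraic families over factorial affine curves. Kuroda [Ku] diagonalized generically diagonalizable groups over principal ideal domains, and over certain factorial domains under further hypotheses.

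For holomorphic families, the best result I know is due to Kuroda, Kutzschebauch and Pełka [KKP, Theorem 1.2]: *over an open Riemann surface every family is linearizable, and it is algebraically linearizable if $G$ is not cyclic.* They ask about algebraic linearization for cyclic $G$, about higher-dimensional $X$, and about $\mathbb C^n$ with $n\ge3$ [KKP, Remarks 1.3 and 1.4].

On $\mathbb C^3$, every faithful algebraic action of an infinite reductive group is linearizable [KR]. The finite case is posed as open in [KR] and [KKP]. Kraft and Russell conjecture that every reductive action on $\mathbb C^3$ which normalizes a variable is linearizable [KR, §1.3]. The smallest previously known non-linearizable actions are on $\mathbb C^4$; see Schwarz [Sc] and, for $S_3$, Freudenburg and Moser-Jauslin [FM].

### New results

**Theorem A.** *Every family over an open Riemann surface is algebraically linearizable. If $G$ is finite, the degree of $\psi$ can be bounded in terms of $G$ and the degree of $\nu$ alone.*

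All members of a family are conjugate to one representation, its *type* (see §5). Call a representation *exceptional* if its image is a nontrivial finite cyclic group acting freely on $\mathbb C^2\setminus\{0\}$. All representations with non-cyclic image are non-exceptional, and so are those whose image contains a pseudo-reflection.

**Theorem B.** *Consider a family over a connected complex manifold $X$ of any dimension.*

1. *If its type is not exceptional, there are polynomial automorphisms $\psi(s)$, holomorphic in $s$, such that all $\psi(s)\nu(\gamma,s)\psi(s)^{-1}$ are linear. Linearizability and algebraic linearizability are then both equivalent to triviality of the resulting $G$-vector bundle. This holds whenever all holomorphic line bundles on $X$ are trivial, for example for $X=\mathbb C^k$.*
2. *For every type, the family is locally algebraically linearizable outside an analytic subset of $X$ of codimension at least two.*

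The obstruction in (1) does occur. The tautological family over the conjugacy class of $\operatorname{diag}(1,-1)$ in $GL_2(\mathbb C)$ has nontrivial eigenline bundles.

**Theorem C.** *For every $d\ge3$, the dihedral group of order $2d$ has an algebraic action on $\mathbb C^3$ which is not algebraically linearizable. Each group element sends the first coordinate $t$ to $\pm t$.*

The case $d=3$ is $S_3$. Thus the algebraic linearization problem has a negative answer in dimension three, the smallest possible dimension, and the Kraft–Russell conjecture is false. In particular, neither Theorem A nor [KKP, Theorem 1.2(b)] extends to $\mathbb C^3$, even for constant families.

Two questions are not settled here: linearization of exceptional families along the codimension-two set in B(2), and holomorphic linearizability of the actions in Theorem C.

### Method

The proof in [KKP] removes infinitely many poles successively and loses control of the degree. We work instead over arbitrary valuation rings, which include all localizations of $\mathcal O(X)$ at primes when $X$ is an open Riemann surface. The reduction step comes from Sathaye [Sa], as used in [KR]. Its termination over non-discrete valuation rings needs a new argument. We globalize by the patching method of Quillen [Q] and Bass–Connell–Wright [BCW].

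Theorem C uses an affine modification [KZ] and Makar-Limanov's method of graded derivations [ML]. Its proof, in §6, is independent of §§2–5.

## 2. Actions over rings

In §§2–5, coefficient rings are integral domains containing $\mathbb C$. An *action over $R$* is an action of $G$ on $R[x,y]$ by $R$-algebra automorphisms which is rational as a complex representation. It induces an action over $R'$ for every $\mathbb C$-algebra map $R\to R'$. The translates of $x,y$ span a finite-dimensional complex vector space, so every action is defined over a finitely generated $\mathbb C$-subalgebra of $R$.

A *coordinate pair over $R$* is a pair $F=(f,g)$ with $R[f,g]=R[x,y]$. For a representation $\rho:G\to GL_2(\mathbb C)$, it is a *$\rho$-pair* if $\gamma F=F\rho(\gamma)$ for all $\gamma\in G$. The action is *linearizable over $R$* if it has a $\rho$-pair for some $\rho$. It is *$R$-linear* if it has a coordinate pair with $Rf+Rg$ stable under $G$.

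If finitely generated projective $R$-modules are free, an $R$-linear action is linearizable. Indeed, $M=Rf+Rg$ is the sum of the modules $W\otimes_{\mathbb C}\operatorname{Hom}_G(W,M)$ over the irreducible representations $W$, and each multiplicity module is finitely generated projective.

We use the following standard facts. Here $K\supset\mathbb C$ is a field.

- **(F1)** (Jung, van der Kulk [vdK].) If $(f,g)$ is a coordinate pair over $K$ with $\deg f\ge\deg g$ and $\deg f>1$, the top homogeneous form of $f$ is a scalar multiple of a power of that of $g$. Hence all coordinate pairs arise from $(x,y)$ by swaps, rescalings and moves $(f,g)\mapsto(f+P(g),g)$.
- **(F2)** Every action over $K$ is linearizable ([Ka]; see [KKP, Lemma 2.5]).
- **(F3)** (Abhyankar–Moh [AM].) If $p,q\in K[T]$ are nonconstant and $K[p,q]=K[T]$, then one of their degrees divides the other.
- **(F4)** If $f,g\in R[x,y]$ form a coordinate pair over $\operatorname{Frac}R$ and $\operatorname{Jac}(f,g)\in R^*$, they form one over $R$. Indeed, after removing constant terms, the formal inverse has coefficients in $R$ and is polynomial.

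Suppose an action over a field has a $\rho$-pair and a $\rho'$-pair. Differentiating the coordinate change at $0$ shows that $\rho\cong\rho'$. So an action over $R$ has a well-defined *type* $\rho$, computed over $\operatorname{Frac}R$. When $\rho$ is reducible we take it diagonal.

Let $\Gamma(R)$ be the group of polynomial automorphisms $\theta$ of $\mathbb A^2_R$ satisfying $\theta(z\rho(\gamma))=\theta(z)\rho(\gamma)$. Any two $\rho$-pairs over $R$ differ by an element of $\Gamma(R)$.

**Lemma 1.** *If $\rho$ is irreducible, $\Gamma(K)$ consists of scalars. If $\rho=\operatorname{diag}(\chi_1,\chi_2)$, then $\Gamma(K)$ is generated by the diagonal linear maps and the maps*
$$(x+cy^m,y)\ \text{ with }\chi_1=\chi_2^m,\qquad (x,y+cx^m)\ \text{ with }\chi_2=\chi_1^m,$$
*where $c\in K$ and $m\ge0$. Consequently $\Gamma(O)\to\Gamma(\kappa)$ is surjective for every local domain $O$ with residue field $\kappa$.*

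*Proof.* Let $\theta=(\theta_1,\theta_2)\in\Gamma(K)$. If $\deg\theta>1$, then by (F1) its top homogeneous part takes values in a line, and this line is $G$-stable. So for irreducible $\rho$ the map $\theta$ is affine. It fixes $0$, and Schur's lemma applies.

Let $\rho$ be diagonal. Suppose that $\deg\theta_1\ge\deg\theta_2$ and $\deg\theta_1>1$. By (F1), some $\theta_1-c\theta_2^m$ has lower degree than $\theta_1$, and comparing top forms gives $\chi_1=\chi_2^m$. This step and its symmetric counterpart reduce us to affine $\theta$. The generators with $m=0$ remove the constant terms. The remaining linear map is diagonal unless $\chi_1=\chi_2$, and in that case the listed maps generate $GL_2(K)$.

All the generators lift from $\kappa$ to $O$. ∎

## 3. Valuation rings

In this section a bar denotes reduction to the residue field. The discrete case of the next lemma is due to Sathaye [Sa, Remark 2.1]. We include a short proof.

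**Lemma 2.** *Let $O$ be a local domain with fraction field $K$ and residue field $\kappa$. Let $f,g\in O[x,y]$ be a coordinate pair over $K$ whose Jacobian is not a unit of $O$. Then $\Omega[\bar f,\bar g]=\Omega[T]$ for some field $\Omega\supset\kappa$ and some $T\in\Omega[x,y]$.*

*Proof.* First let $O$ be a discrete valuation ring with uniformizer $\pi$, and put $A=O[x,y]$. A *chart* is a subalgebra $B=O[u,v]\subset A$, where $(u,v)$ is a coordinate pair over $K$. Put $i(B)=\operatorname{ord}_\pi\operatorname{Jac}(u,v)\ge0$.

For charts $B,B'$, write $B\to B'$ if $B=O[u,v]$ and $B'=O[u/\pi,v]$ for suitable generators. Then $i(B')=i(B)-1$. Call a chart *good* if a chain of arrows, possibly empty, leads from it to $A$.

*Claim: if $B\to B'$, then $B$ is good if and only if $B'$ is.*

One direction is immediate. For the other we induct on $i(B)$. Let $B$ be good. Since $B\ne A$, there is an arrow $B=O[u_1,v_1]\to B_1=O[u_1/\pi,v_1]$ with $B_1$ good. If the ideals $(\pi,u)$ and $(\pi,u_1)$ of $B$ coincide, then $B'=B_1$.

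Otherwise the prime $\mathfrak q=B\cap\pi A$, which contains both ideals, is maximal. Its residue field is finite over $\kappa$ and embeds in $\kappa[x,y]$, so it equals $\kappa$. Hence $\mathfrak q=(\pi,u,v-a)=(\pi,u_1,v_1-a_1)$ with $a,a_1\in O$. The chart
$$C=B[\pi^{-1}\mathfrak q]=O\Big[\frac u\pi,\frac{v-a}\pi\Big]=O\Big[\frac{u_1}\pi,\frac{v_1-a_1}\pi\Big]$$
receives arrows from both $B'$ and $B_1$. By induction $C$ is good, so $B'$ is good. This proves the claim.

By the claim, for a coordinate pair $(u,v)$ over $K$, either all or none of the charts of the form $O[\pi^ju,\pi^kv]$ are good. The first alternative holds for $(x,y)$ and is preserved by swaps and rescalings. It is also preserved by $(u,v)\mapsto(u+P(v),v)$: after rescaling so that $v\in A$, we have $O[\pi^j(u+P(v)),v]=O[\pi^ju,v]$ for large $j$. By (F1), every chart is good.

Since $O[f,g]\ne A$, it follows that $O[f,g]=O[u,v]$ with $\bar u=0$. Thus $\kappa[\bar f,\bar g]=\kappa[\bar v]$.

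For general $O$, let $R_0$ be the $\mathbb C$-algebra generated by the coefficients of $f,g$. The pair is a coordinate pair over $\operatorname{Frac}R_0$. The contraction $\mathfrak p\subset R_0$ of the maximal ideal of $O$ contains the Jacobian, so it is nonzero. The Noetherian local domain $(R_0)_{\mathfrak p}$ is dominated by a discrete valuation ring $O'$ of its fraction field. Apply the first part to $O'$, and take for $\Omega$ a common extension, over $\kappa(\mathfrak p)$, of the residue fields of $O$ and $O'$. ∎

For a valuation ring $O$ of rank one, let $|\cdot|$ be its real absolute value. Extend it to $K[x,y]$ as the maximum over coefficients. The next lemma replaces induction on the order of a pole. It does not require completeness.

**Lemma 3.** *Let $O$ have rank one, and let $g\in O[x,y]$ have nonconstant reduction. Let $I\subset\mathbb Z_{\ge0}$ and $W=\operatorname{span}_K\{g^i:i\in I\}$. If $f\in K[x,y]$ and $\delta=\inf_{w\in W}|f-w|>0$, then the infimum is attained.*

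*Proof.* Fix a monomial order and let $\mu\ne1$ be the leading monomial of $\bar g$. Rescale $g$ by a unit so that $\mu$ has coefficient $1$. Write $g=g_0+g_1$, where $g_1$ consists of the terms above $\mu$. Then $\varepsilon=|g_1|<1$. Let $N$ be the $K$-span of all monomials other than the $\mu^i$ with $i\in I$.

The leading term of $g_0^i$ is $\mu^i$. By division, every $h\in K[x,y]$ can be written as $\sum_{i\in I}c_ig_0^i+r$ with $r\in N$ and $|c_i|\le|h|$. Since $|g^i-g_0^i|\le\varepsilon$, the polynomial $h$ differs from an element of $W+N$ by a polynomial of norm at most $\varepsilon|h|$. Iterating finitely often gives
$$f=w+r+h,\qquad w\in W,\quad r\in N,\quad |h|<\delta .$$
As $|r+h|\ge\delta$, we have $|r|=|f-w|>|h|$.

We claim that $|r+w'|\ge|r|$ for all $w'\in W$. If not, rescale so that $|r|=|w'|=1$ and $\bar r=-\bar w'$. The $\bar g^i$ are linearly independent, so $\bar w'$ is a nonzero combination of the $\bar g^i$ with $i\in I$. Its leading monomial is then some $\mu^i$ with $i\in I$, which cannot occur in $\bar r$. This proves the claim.

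Hence $|f-w+w'|=|r+w'|\ge|f-w|$ for all $w'\in W$. ∎

**Proposition 4.** *Every action over a valuation ring $O$ is linearizable.*

*Proof.* Intersecting $O$ with a finitely generated field over which the action is defined, we may assume that $O$ has finite rank. We induct on the rank. Rank zero is (F2). Let $K=\operatorname{Frac}O$, let $\kappa$ be the residue field, and let $\rho$ be the type.

*Rank one, $\rho$ irreducible.* Multiply a $\rho$-pair $(f,g)$ over $K$ by a scalar so that $\max(|f|,|g|)=1$. Then $\bar f,\bar g$ span a two-dimensional irreducible representation over every extension of $\kappa$. If the Jacobian were not a unit, Lemma 2 would place this representation in a $G$-stable algebra $\Omega[T]$. This is impossible, because the filtration by degree in $T$ is $G$-stable and has quotients of dimension at most one. So (F4) applies.

*Rank one, $\rho$ reducible.* Call a coordinate pair over $K$ *normalized* if its entries are semi-invariants in $O[x,y]$ with nonconstant reductions. Such pairs exist. Start with a $\rho$-pair over $K$, subtract the constant term from each invariant entry, and rescale each entry to norm one. A nonzero semi-invariant with nontrivial character is automatically nonconstant.

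Choose a normalized pair $(f,g)$ with $\deg\bar g$ minimal, allowing either order of the entries. Let $\chi,\chi'$ be the characters of $f,g$, and put
$$W=\operatorname{span}_K\{g^i: i\ge0,\ (\chi')^i=\chi\}.$$
For $w\in W$ we have
$$|f-w|\ge|\operatorname{Jac}(f-w,g)|=|\operatorname{Jac}(f,g)|>0.$$
By Lemma 3, after subtracting an element of $W$ from $f$ and rescaling, we may assume that
$$1=|f|\le|f-w|\quad\text{for all }w\in W.\tag{1}$$

For $w\in W\cap O[x,y]$, the reduction of $f-w$ is nonzero by (1). If it were constant, then $\chi$ would be trivial and $1\in W$, and subtracting a lift of the constant would contradict (1). So all these pairs $(f-w,g)$ are normalized. Replace $f$ by such an $f-w$ whose reduction has least degree. By the choice of $g$, we have $\deg\bar f\ge\deg\bar g$.

Suppose that $\operatorname{Jac}(f,g)$ is not a unit. By Lemma 2, $\Omega[\bar f,\bar g]=\Omega[T]$, say $\bar f=p(T)$ and $\bar g=q(T)$. By (F3), $\deg p=m\deg q$ for some $m\ge1$. Each $\gamma\in G$ preserves $\Omega[T]$, so it acts by $T\mapsto a_\gamma T+b_\gamma$. Comparing leading coefficients gives
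$$\chi(\gamma)=a_\gamma^{\deg p}=\chi'(\gamma)^m .$$
Hence $g^m\in W$. The top forms of $\bar f$ and $\bar g^m$ are proportional, with ratio in $\kappa$. If $c\in O$ lifts this ratio, the reduction of $f-cg^m$ has smaller degree than $\bar f$, a contradiction. So the Jacobian is a unit, and (F4) applies.

*Rank at least two.* Choose a nonzero, nonmaximal prime $\mathfrak p$. Both $O_{\mathfrak p}$ and $O/\mathfrak p$ are valuation rings of smaller rank, and $O$ is the inverse image of $O/\mathfrak p$ under $O_{\mathfrak p}\to\kappa(\mathfrak p)$.

By induction there is a $\rho$-pair $F$ over $O_{\mathfrak p}$. Its reduction shows that the action over $O/\mathfrak p$ has type $\rho$, so by induction there is also a $\rho$-pair $F'$ over $O/\mathfrak p$. Over $\kappa(\mathfrak p)$ the two pairs differ by an element of $\Gamma(\kappa(\mathfrak p))$. This element lifts to $\Gamma(O_{\mathfrak p})$ by Lemma 1, so we may assume that $F$ reduces to $F'$. Then $F$ has coefficients in $O$. Its Jacobian is a unit modulo $\mathfrak p$, hence a unit, and (F4) applies. ∎

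## 4. Normal local rings

**Proposition 5.** *Every action of non-exceptional type over a normal Noetherian local domain $R$ is linearizable.*

*Proof.* We may assume that $\rho$ is faithful, $G\neq1$, and $R$ is not a field. Let $K$ and $\kappa$ be the fraction and residue fields. Fix a $\rho$-pair $F=(f,g)$ over $K$. For every height-one prime $\mathfrak p$, Proposition 4 gives a $\rho$-pair $F_{\mathfrak p}$ over $R_{\mathfrak p}$. Recall that $R=\bigcap_{\mathfrak p} R_{\mathfrak p}$.

Suppose that $\rho=\operatorname{diag}(\chi_1,\chi_2)$ and each character is a nonnegative power of the other. Then both are injective, so $G\subset\mathbb C^*$ acts freely off the origin. Since $\rho$ is not exceptional, $G$ is infinite, and both exponents must be $1$. By Lemma 1, after possibly interchanging the characters, one of the following two cases therefore always occurs.

*Case 1: $\Gamma(K)$ consists of linear maps.* Then $F$ and all the $F_{\mathfrak p}$ span the same $K$-vector space. Let $F'$ be its unique basis with linear part $(x,y)$. For every $\mathfrak p$, this basis is obtained from $F_{\mathfrak p}$ by a matrix in $GL_2(R_{\mathfrak p})$. So $F'$ has coefficients in $R$, and $G$ acts on it by matrices over $R$. Its Jacobian is $1$. The action is thus $R$-linear, and it is linearizable because $R$ is local.

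*Case 2: $\rho$ is diagonal and, over every field, each element of $\Gamma$ has the form $(ax+P(y),by)$.* Then the second entry of a $\rho$-pair over a field is unique up to a scalar.

Let $O$ be any valuation ring of $K$ dominating $R$, and let $(f_O,g_O)$ be a $\rho$-pair over $O$. Its reduction shows that the action over $\kappa$ has type $\rho$. Fix a $\rho$-pair $(f_0,g_0)$ over $\kappa$. After possibly interchanging $x$ and $y$, we have $\partial_yg_0(0,0)\ne0$.

The reduction of $g_O$ is a nonzero multiple of $g_0$, so $\partial_yg_O(0,0)\in O^*$. Since $g\in K^*g_O$, we may rescale $g$ so that $\partial_yg(0,0)=1$. Then $g\in O[x,y]$ for every such $O$. A normal local domain is the intersection of the valuation rings dominating it, so $g\in R[x,y]$.

Rescale $f$ so that $\operatorname{Jac}(f,g)=1$. The gradient of $g$ at the origin is unimodular, so $g$ is a unit multiple of the second entry of each $F_{\mathfrak p}$. After rescaling by units we therefore have
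$$F_{\mathfrak p}=(f+P_{\mathfrak p}(g),\,g),\qquad P_{\mathfrak p}\in K[Y].$$
For all but finitely many $\mathfrak p$ we have $f\in R_{\mathfrak p}[x,y]$ and can take $P_{\mathfrak p}=0$. Let $n$ bound the degrees of the $P_{\mathfrak p}$.

Put $e=g(0,0)$. Since $g(0,y)-e=y+\cdots$ has coefficients in $R$, every $h\in K[x,y]$ has a unique formal expansion
$$h(0,y)=\sum_{j\ge0}c_j(h)\,(g(0,y)-e)^j,$$
and $c_j(h)\in R_{\mathfrak p}$ whenever $h\in R_{\mathfrak p}[x,y]$. The $K$-linear operator
$$\Pi h=h-\sum_{j\le n}c_j(h)(g-e)^j$$
preserves each $R_{\mathfrak p}[x,y]$ and kills each $P_{\mathfrak p}(g)$. Hence $\Pi f=\Pi(f+P_{\mathfrak p}(g))$ lies in every $R_{\mathfrak p}[x,y]$, and so in $R[x,y]$.

Let $f'$ be the $\chi_1$-isotypic component of $\Pi f$. It lies in $R[x,y]$ and in $f+K[g]$. By (F4), $(f',g)$ is a $\rho$-pair over $R$. ∎

## 5. Patching, and the proofs of Theorems A and B

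**Proposition 6.** *If an action over $R$ is linearizable over $R_{\mathfrak m}$ for every maximal ideal $\mathfrak m$, then it is $R$-linear.*

*Proof.* Assume that $\rho$ is nontrivial, and let $K=\operatorname{Frac}R$. Choose nonzero $a_1,\dots,a_k$ generating the unit ideal, and $\rho$-pairs $F_i$ over $R_{a_i}=R[1/a_i]$.

*A fixed point.* Each $F_i$ identifies the fixed locus in $\mathbb A^2_K$ with a linear space of dimension at most one. The transition maps between these identifications are therefore affine, so barycentres of fixed points are well defined.

Put $o_i=F_i^{-1}(0)$. Choose $N$ with $a_i^NF_j(o_i)\in R_{a_j}^2$ for all $i,j$, and write $\sum c_ia_i^N=1$. The barycentre $o$ of the $o_i$ with weights $c_ia_i^N$ satisfies $F_j(o)\in R_{a_j}^2$ for every $j$. Hence $o\in R^2$. Translate $o$ to the origin and subtract the constant terms from the $F_i$.

*Patching.* Define $L(\gamma)\in GL_2(R)$ by requiring that $(\gamma x,\gamma y)$ have linear part $(x,y)L(\gamma)$. An *$L$-pair* is a coordinate pair $F\equiv(x,y)\bmod (x,y)^2$ with $\gamma F=FL(\gamma)$. Multiplying $F_i$ by the inverse of its linear part gives an $L$-pair over $R_{a_i}$.

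It suffices to show that the elements $a$ for which an $L$-pair exists over $R_a$, together with $0$, form an ideal. Only closure under sums needs proof. Let $F_a,F_b$ be $L$-pairs over $R_a,R_b$, with $a+b\ne0$. Replacing $R$ by $R_{a+b}$, we may assume that $aR+bR=R$, and we must find an $L$-pair over $R$.

Write $F_a=\theta(F_b)$. The automorphism $\theta$ over $R_{ab}$ fixes $0$, is tangent to the identity there, and commutes with $L$. The same holds over $R_{ab}[\lambda]$ for $\theta_\lambda(z)=\lambda^{-1}\theta(\lambda z)$, and $\theta_0=\mathrm{id}$. Put
$$\Theta(\lambda,\mu)=\theta_{\lambda+\mu}\circ\theta_\lambda^{-1}.$$
This is the identity modulo $\mu$. So for large $n$, the map $\Theta(\lambda,a^n\mu)$ has coefficients in $R_b[\lambda,\mu]$, and $\Theta(\lambda,b^n\mu)$ has coefficients in $R_a[\lambda,\mu]$.

Write $a^nc+b^nc'=1$. Then $\theta=\alpha\circ\beta$, where
$$\alpha=\Theta(a^nc,b^nc'),\qquad\beta=\Theta(0,a^nc).$$
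By (F4) these are automorphisms over $R_a$ and $R_b$ respectively. Hence $\alpha^{-1}(F_a)=\beta(F_b)$ is an $L$-pair over $R_a\cap R_b=R$. ∎

A *Prüfer domain* is a domain whose localizations at primes are valuation rings. A *Bézout domain* is one whose finitely generated ideals are principal. Bézout domains are Prüfer, and their finitely generated projective modules are free.

**Theorem 7.** *An action over $R$ is $R$-linear in each of the following cases:*

1. *$R$ is a Prüfer domain;*
2. *$R$ is integrally closed and the type is not exceptional.*

*In particular, every action over a Bézout domain is linearizable.*

*Proof.* Case (1) follows from Propositions 4 and 6. In case (2), the action is defined over a finitely generated subalgebra. Its normalization is Noetherian and contained in $R$. Apply Propositions 5 and 6 to that normalization. ∎

**Lemma 8.** *A family over $X$ defines an action over $\mathcal O(X)$ by $\gamma h=h\circ\nu(\gamma^{-1},\cdot)$. Every member of the family has the type of this action.*

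*Proof.* The coefficients $c(\gamma,s)$ of $\nu$ are holomorphic. By Baire's theorem and the identity theorem, $\deg\nu$ is bounded on each of the finitely many components of $G\times X$.

For fixed $s$, the translates of $x,y$ therefore span a finite-dimensional holomorphic representation of $G$. It is algebraic because $G$ is reductive, so $c(\cdot,s)\in\mathbb C[G]$. Write $\mathbb C[G]$ as an increasing union of finite-dimensional spaces $E_n$. The sets $\{s:c(\cdot,s)\in E_n\}$ are analytic and cover $X$, so one of them is $X$. Thus $c\in E_n\otimes\mathcal O(X)$, and the action is rational.

Given $s$, choose a valuation ring of $\operatorname{Frac}\mathcal O(X)$ dominating the localization of $\mathcal O(X)$ at $s$. Proposition 4 gives a $\rho$-pair over it. Reducing this pair shows that the member at $s$ has type $\rho$. ∎

A $\rho$-pair over $\mathcal O(X)$ gives an algebraic linearization, namely $\psi(s)=F(s,\cdot)$.

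**Proof of Theorem A.** For an open Riemann surface, $\mathcal O(X)$ is a Bézout domain. Indeed, Weierstrass's theorem gives greatest common divisors, and by Cartan's Theorem B finitely many functions without common zeros generate the unit ideal. Theorem 7 gives the first assertion.

Now fix a finite group $G$ and a degree $d$, and suppose there is no uniform bound. Then there are Bézout domains $R_n$ with actions of degree at most $d$ which have no linearizing pair of degree at most $n$. A nonprincipal ultraproduct of the $R_n$ is a Bézout domain containing $\mathbb C$, and it inherits an action of degree at most $d$.

By Theorem 7 this action has a $\rho$-pair, of some degree $D$. The pair and its inverse satisfy finitely many polynomial identities expressing invertibility and equivariance. These identities hold over infinitely many $R_n$, which is a contradiction for $n\ge D$. ∎

**Proof of Theorem B.** (1) The domain $\mathcal O(X)$ is integrally closed, so Theorem 7(2) gives $\psi$. A trivialization of the resulting $G$-vector bundle gives an algebraic linearization. Conversely, the fibre derivative of a holomorphic linearization along the zero section trivializes this $G$-bundle.

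The bundle is an irreducible representation tensored with a line bundle, a sum of two eigenline bundles, or a trivial bundle with scalar action. It is therefore trivial if all line bundles on $X$ are.

(2) Let $K=\operatorname{Frac}\mathcal O(X)$. The space of valuation rings of $K$ containing $\mathcal O(X)$ is quasi-compact in the Zariski topology. By Proposition 4 there are thus finitely many $\rho$-pairs $F_i$ over $K$ such that each of these valuation rings contains, for some $i$, the coefficients of $F_i$ and $\operatorname{Jac}(F_i)^{-1}$. Let $Z$ be the union of the indeterminacy sets of these finitely many meromorphic functions. It is analytic of codimension at least two.

For $s\notin Z$, choose a valuation ring $O$ of the field of meromorphic germs at $s$ which dominates $\mathcal O_{X,s}$. For each of our nonzero functions $\varphi$, either $\varphi$ or $1/\varphi$ is holomorphic at $s$. By domination, $\varphi\in O$ then implies that $\varphi$ is holomorphic at $s$. Applying the preceding paragraph to $O\cap K$, some $F_i$ is holomorphic near $s$ with nonvanishing Jacobian. By (F4) it linearizes the family there. ∎

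## 6. Proof of Theorem C

### The action

Let $d\ge3$, put $m=d-1\ge2$, and let $\zeta$ be a primitive $d$-th root of unity. The dihedral group $G=\langle r,\sigma\rangle$ of order $2d$ acts on $B=\mathbb C(t)[x,y]$ by
$$r:(t,x,y)\mapsto(t,\zeta x,\zeta^{-1}y),\qquad \sigma:(t,x,y)\mapsto(-t,y,x).$$
Define
$$u=\frac{x-y^m}{t-1},\qquad v=\frac{y-x^m}{t+1},\qquad A=\mathbb C[t,x,y,u,v]\subset B.$$
We have $ru=\zeta u$, $rv=\zeta^{-1}v$, $\sigma u=-v$ and $\sigma v=-u$. So $G$ acts on $A$.

To see that $A$ is a polynomial ring, put
$$p=x-\tfrac12(t+1)y^m,\qquad q=y+\tfrac12(t-1)p^m .$$
Then $\mathbb C[t,p,q]=\mathbb C[t,x,y]$. In this ring, $p\equiv x-y^m \pmod{t-1}$ and $q\equiv y-x^m\pmod{t+1}$. Therefore
$$A=\mathbb C\Big[t,\ \frac p{t-1},\ \frac q{t+1}\Big].$$
We have obtained an algebraic action of $G$ on $\mathbb C^3$ sending $t$ to $\pm t$.

### The obstruction

Suppose this action is linearizable. Irreducible representations of $G$ have dimension at most two, so every three-dimensional representation has a one-dimensional summand. Differentiation along that summand is a nonzero locally nilpotent derivation $D$ of $A$ satisfying
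$$\gamma D\gamma^{-1}\in\mathbb C^*D\qquad\text{for all }\gamma\in G.\tag{2}$$
We show that no such $D$ exists.

Grade $B$ by total degree in $x,y$, with $\mathbb C(t)$ in degree zero. The group $G$ preserves this grading. Let $\hat A\subset B$ be the algebra spanned by the top homogeneous forms $\hat a$ of the nonzero elements $a\in A$.

**Step 1: the algebra $\hat A$.** The relations $y^m=x-(t-1)u$ and $x^m=y-(t+1)v$ show that $A$ is spanned over $\mathbb C[t]$ by the elements
$$u^iv^jx^ky^l,\qquad i,j\ge0,\quad 0\le k,l<m.$$
Their top forms are
$$\pm\frac{x^{mj+k}\,y^{mi+l}}{(t-1)^i(t+1)^j}.$$
These involve pairwise distinct monomials in $x,y$, so they cannot cancel. They therefore form a $\mathbb C[t]$-basis of $\hat A$. Putting $U=y^m/(t-1)$ and $V=x^m/(t+1)$, we obtain
$$\hat A\cong\mathbb C[t,x,y,U,V]\big/\big((t-1)U-y^m,\ (t+1)V-x^m\big).\tag{3}$$
There are no further relations, since the monomials $U^iV^jx^ky^l$ with $k,l<m$ span the right side over $\mathbb C[t]$ and map to a basis.

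**Step 2: the top component of $D$.** The derivation $D$ extends to $B$ as $D(t)\partial_t+D(x)\partial_x+D(y)\partial_y$. This is a finite sum of homogeneous derivations. Let $\hat D\ne0$ be the one of highest degree, say $e$.

For nonzero $a\in A$, the element $D^na$ has degree at most $\deg a+ne$, and its component in that degree is $\hat D^n\hat a$. So $\hat D^n\hat a$ is either zero or the top form of $D^na$. Hence $\hat D$ preserves $\hat A$ and is locally nilpotent on it. Since $G$ preserves the grading, $\hat D$ also satisfies (2).

**Step 3: $\hat D(t)=0$.** By (3), and since $m\ge2$, the threefold $\operatorname{Spec}\hat A$ is singular at every point with $t=1$, $U=0$, and at every point with $t=-1$, $V=0$.

Take a point with $t\ne\pm1$ and $xy\ne0$. Such points are smooth and dense. The orbit of this point under $\exp(\tau\hat D)$, $\tau\in\mathbb C$, stays in the smooth locus. Along the orbit, $t,x,y,U,V$ are polynomials in $\tau$.

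The polynomials $t-1$ and $U$ have no common zero, and their product is the nonzero $m$-th power $y^m$. Hence $t-1=\alpha^m$ for some $\alpha\in\mathbb C[\tau]$. Likewise $t+1=\beta^m$. Then
$$2=\beta^m-\alpha^m=\prod_{\xi^m=1}(\beta-\xi\alpha).$$
Every factor is constant, and there are at least two factors, so $\alpha$ is constant. Thus $t$ is constant along the orbit. It follows that $\hat D(t)$ vanishes on a dense set, so $\hat D(t)=0$.

**Step 4: the contradiction.** The ring $B$ is the localization of $\hat A$ at $\mathbb C[t]\setminus\{0\}$. By Step 3, $\hat D$ is therefore a nonzero, homogeneous, locally nilpotent $\mathbb C(t)$-derivation of $\mathbb C(t)[x,y]$.

Rentschler's theorem [Re] states that the kernel of a nonzero locally nilpotent derivation of a polynomial ring in two variables over a field of characteristic zero is generated by a coordinate. A coordinate has nonzero linear part, and $\ker\hat D$ is graded. So $\ker\hat D$ contains a nonzero linear form. Since $\hat D\ne0$, the intersection
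$$\ell=\ker\hat D\cap\big(\mathbb C(t)x+\mathbb C(t)y\big)$$
is one-dimensional over $\mathbb C(t)$. By (2), it is $G$-stable.

Because $\zeta\ne\zeta^{-1}$, the only $r$-stable lines are $\mathbb C(t)x$ and $\mathbb C(t)y$. But $\sigma$ interchanges them. This contradiction proves Theorem C. ∎
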